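# Asymptotic stability of pure-power NLS solitons on the line without the Fermi golden rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the soliton of $iu_t+u_{xx}+|u|^{p-1}u=0$ is asymptotically stable under arbitrary small $H^1$ perturbations for every $p\in[2,3+\sqrt3)\setminus\{3\}$. The same holds for every $p\in[3+\sqrt3,5)$ outside a sequence tending to $5$. We assume no symmetry, spectral hypothesis or Fermi golden rule. Instead we show that a persistent internal oscillation would force the solution to vanish at points far out in its tail. The nonlinearity is not smooth there, and the resulting singularity must radiate.

## 1. Introduction

Let $f(u)=|u|^{p-1}u$ and $\alpha=2/(p-1)$. The equation
$$iu_t+u_{xx}+f(u)=0,\qquad x\in\mathbb R,\tag{1}$$
has the solution $e^{it}Q$, where $Q=(\frac{p+1}2)^{\alpha/2}\operatorname{sech}^\alpha(x/\alpha)$. For $1<p<5$, solutions in $H^1$ are global and $Q$ is orbitally stable [CL]: for each $\delta>0$, data close enough to $Q$ in $H^1$ satisfy
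$$\sup_t\,\inf_{\gamma,y}\|u(t)-e^{i\gamma}Q(\cdot-y)\|_{H^1}\le\delta.\tag{2}$$

Asymptotic stability in $H^1$ is a problem dating from the 1980s; see [CM1]. It is false for $p=3$, where there are breathers arbitrarily close to $Q$. For every other $p\in[2,5)$ the linearized equation has an *internal mode*, a localized oscillation of frequency $\lambda(p)\in(0,1)$, which only the nonlinearity can damp.

### Previous results

The best results are due to Cuccagna and Maeda.

* [CM1] treats even data and $0<|p-3|\ll1$. It notes that, given the numerics of [CGNT], the proof extends to $p>2$ with $\lambda>1/2$, outside an unspecified discrete set.
* [CM2] treats even data, assuming that $\lambda(p)$ is decreasing. It covers generic $p$ with $1/3<\lambda<1/2$, and it covers $1/4<\lambda<1/3$ conditionally on a Fermi golden rule. Smaller $\lambda$ is excluded because $f$ is not smooth enough.
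* [CM3] treats general data and $0\le2-p\ll1$, outside an unspecified discrete set and assuming numerically computed spectral facts.

Martel [M1, M2] and Rialland [R] treat other nonlinearities close to the cubic one. Whenever an internal mode is present, these works rely on the nonvanishing of a Fermi golden rule coefficient, as does the recent work [CLY] on moving kinks. To my knowledge, asymptotic stability for (1) was not known for any explicitly given exponent.

### The result

Put $\nu_k=1-\sqrt{1-k\lambda}$ and $N=\lceil1/\lambda\rceil$. Call $\lambda\in(0,1)$ *exceptional* if $1/\lambda$ is an integer, or if
$$n\nu_j=n'\nu_k\quad\text{for some integers }1\le j<k\le N-1,\quad 1\le n,n'\le2N.$$
No $\lambda>1/2$ is exceptional. Let $\mathcal E$ be the set of $p\in[2,5)\setminus\{3\}$ for which $\lambda(p)$ is exceptional.

**Theorem 1.** *The set $\mathcal E$ is contained in $[3+\sqrt3,5)$ and can accumulate only at $5$. Let $p\in[2,5)$ with $p\ne3$ and $p\notin\mathcal E$. If $\|u(0)-Q\|_{H^1}$ is small enough, there are $\ell_+$ near $1$, $v_+$ near $0$, and real functions $\gamma(t),y(t)$ such that*
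$$e^{-i\gamma(t)}u(t,x+y(t))\longrightarrow e^{iv_+x}\ell_+^{-\alpha}Q(x/\ell_+)\qquad(t\to+\infty),$$
*weakly in $H^1$ and uniformly on compact sets.*

This settles the problem for all $2\le p<3+\sqrt3=4.732\ldots$, including the quadratic and quartic equations. It also covers internal modes of arbitrarily low frequency. The cases $p<2$ and $p\in\mathcal E$ are not treated here.

### Method

Alammari and Snelson [AS], studying kinks, build solutions with prescribed behavior at infinity from Volterra equations. They compute the mismatch at the origin, the Evans function, by pairing the perturbation with a bounded, non-decaying solution of the unperturbed equation. The sign of this pairing decides whether a threshold resonance becomes an eigenvalue.

A similar sign criterion appears in variational form in Section 2. In Section 3 a similar pairing appears as a solvability condition when we solve for every time harmonic of a would-be breather of amplitude $\epsilon$. This gives an exact mismatch $R^\epsilon$, with one component for each radiating harmonic. Section 4 proves $R^\epsilon\ne0$ by examining a harmonic of order $\log^4(1/\epsilon)$. Section 5 shows that the mismatch is square integrable in time along every solution near $Q$.

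Section 5 uses the virial estimate of [KMM], a version of the localized radiation test of [KM], and a quadratic velocity estimate as in [M1]. Modulating around a profile that contains the internal mode, and combining a virial estimate with a smoothing estimate, are ideas from [CM1, CM2].

**Notation.** Throughout, $2\le p<5$ and $p\neq3$, so $Df$ is locally Lipschitz. We write $\langle u,v\rangle=\operatorname{Re}\int u\bar v$ and $\|u\|_\beta=\|e^{\beta|x|}u\|_{L^2}$, with associated spaces $L^2_\beta$ and $H^k_\beta$. Also $\sigma_3=\operatorname{diag}(1,-1)$ and $\Lambda=\alpha+x\partial_x$. The letter $c$ denotes small positive constants.

## 2. The linearized operator

The linearized equation is $iw_t=Lw$, where
$$Lw=-w''+w-Df(Q)w=L_+\operatorname{Re}w+iL_-\operatorname{Im}w,$$
with $L_+=-\partial^2+1-pQ^{p-1}$ and $L_-=-\partial^2+1-Q^{p-1}$. Their kernels are spanned by $Q'$ and $Q$. At time frequency $\tau$, the equation for $(w,\bar w)$ is $\mathcal H(\tau)\psi=0$, where $\psi=(\psi_+,\psi_-)$ and
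$$\mathcal H(\tau)=-\partial^2+1-\tau\sigma_3-W,\qquad W=\frac{Q^{p-1}}2\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix}=O(e^{-|x|}).$$

**Proposition 2.** *There are $\lambda\in(0,1)$ and a real, even, decaying solution $\Xi$ of $\mathcal H(\lambda)\Xi=0$, with $\int(\Xi_+^2-\Xi_-^2)=1$, such that:*

1. *If $\tau>0$, $\mathcal H(\tau)\psi=0$, $\psi\ne0$ and $\psi'\in L^2$, then $\tau=\lambda$ and $\psi\in\mathbb C\,\Xi$.*
2. $\lim_{x\to+\infty}e^{\sqrt{1-\lambda}\,x}\,\Xi_+(x)\ne0$.
3. *$\lambda^2\ge1-(p-3)^2/4$, and $\lambda$ is analytic in $p\in(3,5)$.*

The eigenvalue count is known from [CGNT, KS]. Part 1 also excludes a threshold resonance, which was known near $p=3$ [CG] and outside a discrete set [CM2].

*Proof.* Since $W$ decays exponentially, at each end of the line there is a basis of solutions asymptotic to the free ones. Call a solution *fast* if it is $O(e^{-\sqrt{1+\tau}|x|})$ at both ends. A solution with $\psi'\in L^2$ decays exponentially if $\tau<1$, is bounded if $\tau=1$, and is fast if $\tau>1$.

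*Conjugation.* Put $y=x/\alpha$, $V=\operatorname{sech}^2y$, $S=\partial_y+\alpha\tanh y$ and $K_\nu=-\partial_y^2+\alpha^2-\nu(\nu+1)V$. Direct computation gives the identities of [CGNT, §3]:
$$\alpha^2L_+=K_{\alpha+1},\quad\alpha^2L_-=S^*S,\quad SS^*=K_{\alpha-1},\quad SK_{\alpha+1}S^*=S^*K_{\alpha-2}S.$$
With $u=\psi_++\psi_-$ and $v=\psi_+-\psi_-$, the equation reads $L_+u=\tau v$, $L_-v=\tau u$. Set $\tilde v=S^2v$ and $\tilde u=(\alpha^2\tau)^{-1}K_{\alpha-2}\tilde v$. Then
$$K_{\alpha-1}\tilde u=\alpha^2\tau\tilde v,\qquad (S^*)^2\tilde u=(\alpha^2\tau)^2u.$$
So $\varphi=(\tilde u+\tilde v,\tilde u-\tilde v)$ solves $\tilde{\mathcal H}(\tau)\varphi=0$, where
$$\tilde{\mathcal H}(\tau)=-\partial_y^2+\alpha^2(1-\tau\sigma_3)-V\mathsf M,\qquad\mathsf M=\begin{pmatrix}a^2&a\\a&a^2\end{pmatrix},\quad a=\alpha-1.$$
This is a bijection of solution spaces that preserves parity, boundedness and exponential decay rates. Note that $0<|a|\le1$ and $|a|<\alpha$.

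*There is no nonzero fast solution.* We follow Perelman [P]. Let $t=\tanh y$ and $m=\alpha\sqrt{1+\tau}$. In the variable $t$, the only singular points of the system are $\pm1$ and $\infty$, and all are regular. By the Frobenius method, a fast solution is $(1-t^2)^{m/2}P(t)$ with $P$ analytic at $\pm1$. Thus $P$ is entire with polynomial growth, hence a polynomial, say of degree $n$. The leading terms at infinity show that $(m+n)(m+n+1)$ is an eigenvalue $a^2\pm a$ of $\mathsf M$. This is impossible since $m>|a|$.

*The threshold form.* On real $\varphi$ with $\varphi_+'\in L^2$ and $\varphi_-\in H^1$, let
$$q(\varphi)=\int|\varphi'|^2+2\alpha^2\varphi_-^2-V\varphi\cdot\mathsf M\varphi.$$
On the resonance $(1,0)$ of the free operator, $q=-2a^2<0$.

If $\int V\varphi_+=0$, the Legendre expansion in $t$ gives $\int\varphi_+'^2\ge2\int V\varphi_+^2$. Using $2|a\varphi_+\varphi_-|\le a^2\alpha^{-2}\varphi_+^2+\alpha^2\varphi_-^2$, we get
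$$q(\varphi)\ge(2-a^2-a^2\alpha^{-2})\int V\varphi_+^2+(\alpha^2-a^2)\int\varphi_-^2.$$
So $q$ is positive definite on a hyperplane containing all odd functions. In particular it is not nonpositive on any plane.

A bounded solution at $\tau=1$ is a null vector of the bilinear form of $q$. With $(1,0)$ it would span a nonpositive plane, so there is none.

One of $K_{\alpha-1},K_{\alpha-2}$ is at least $\alpha^2$, and the other is at least $\alpha^2-a^2$. Hence $\tilde{\mathcal H}(0)>0$, whereas $\tilde{\mathcal H}(1)$ has negative spectrum. The bottom of the spectrum therefore vanishes at some $\lambda\in(0,1)$, and it is then an eigenvalue.

A decaying solution with $0<\tau<1$ has $q(\varphi)=(1-\tau^{-1})\langle\tilde{\mathcal H}(0)\varphi,\varphi\rangle<0$. Solutions with different $\tau$ are $q$-orthogonal. So there is only one, and it is even. This proves part 1. The normalization is possible because $\lambda\int uv=\langle L_-v,v\rangle>0$.

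Part 2 holds because $\Xi$ is not fast. The two operator bounds give $\alpha^4\lambda^2\ge\alpha^2(\alpha^2-a^2)$, and $a/\alpha=(3-p)/2$. Finally, the normalization shows that $\lambda$ is an algebraically simple isolated eigenvalue of $\sigma_3\mathcal H(0)$, so it is analytic in $p$. ∎

**The set $\mathcal E$.** Part 3 gives $\lambda>1/2$ for $p<3+\sqrt3$. The quantity $\lambda\partial_\lambda\log\nu_k=\frac12+\frac12(1-k\lambda)^{-1/2}$ increases with $k$, so $\nu_k/\nu_j$ is strictly monotone in $\lambda$. Exceptional frequencies therefore accumulate only at $0$. On $(3,5)$ the function $\lambda(p)$ is positive and analytic, and it is nonconstant since it tends to $1$ as $p\to3$. This proves the first sentence of Theorem 1.

Let $\mathcal Z$ be the real span of
$$iQ,\ \ \Lambda Q;\qquad Q',\ \ ixQ;\qquad\Xi_++\Xi_-,\ \ i(\Xi_+-\Xi_-).\tag{3}$$
It is invariant under $iL$, with eigenvalues $0,\pm i\lambda$. The form $\langle i\,\cdot,\cdot\rangle$ is nondegenerate on $\mathcal Z$. Indeed, the three pairs are mutually orthogonal for this form, and each pair is nondegenerate (the first because $\alpha\ne\frac12$).

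Put $\zeta=e^{-\langle x\rangle/A}$, where $\langle x\rangle=\sqrt{1+x^2}$.

**Lemma 3.** *Fix $0<\beta<\sqrt{1-\lambda}$. For each $\sigma>0$ there is $C_\sigma$ such that, for all $A\ge C_\sigma$, $\tau\in\mathbb R$ and $\psi\in H^1(\mathbb R;\mathbb C^2)$,*
$$\|\psi\|_{-\beta}\le\sigma\|(\zeta\psi)'\|_{L^2}+C_\sigma\Big(\|\mathcal H(\tau)\psi\|_{-\beta}+\sum_{\phi\text{ in }(3)}\Big|\int\psi_+\bar\phi-\psi_-\phi\Big|\Big).$$

*Proof.* Otherwise there are $A_n\to\infty$, $\tau_n$ and $\psi_n$ with $\|\psi_n\|_{-\beta}=1$ and $\|(\zeta_n\psi_n)'\|_{L^2}\le1/\sigma$, for which the bracket tends to zero. Then $|\zeta_n\psi_n|\lesssim\langle x\rangle^{1/2}$. A subsequence converges locally uniformly and in $L^2_{-\beta}$ to some $\psi\ne0$ with $\psi'\in L^2$.

Since $\tau_n\psi_n$ is bounded as a distribution, we may assume $\tau_n\to\tau$, and then $\mathcal H(\tau)\psi=0$. Apply Proposition 2, exchanging components if $\tau<0$, or use the kernels of $L_\pm$ if $\tau=0$. It follows that $\psi$ lies in the complex span of the vectors $(\phi,\bar\phi)$, $\phi\in\mathcal Z$. All six pairings vanish, so $\psi=0$ by nondegeneracy, a contradiction. ∎

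## 3. Periodic profiles and their mismatch

From now on $p\notin\mathcal E$, so $(N-1)\lambda<1<N\lambda$. Fix
$$0<\kappa<\min\{\lambda/4,\ 1-(N-1)\lambda\},\qquad\rho=e^{-2\kappa|x|}.$$
In Sections 3 and 4, functions are even in $x$.

**Lemma 4.** *Fix $\tau_0>1$. For $\tau\ge\tau_0$, the real even solutions of $\mathcal H(\tau)g=0$ in $L^2_{-\kappa}$ form a line. Choose $g_\tau$ on it with $\|g_\tau\|_{-\kappa}=1$, and let $\Pi(\tau)F=\rho g_\tau\int F\cdot g_\tau$. This is an orthogonal projection in $L^2_\kappa$. With $\xi=\sqrt{\tau-1}$, the following hold uniformly in $\tau$.*

1. *$\mathcal H(\tau)$ maps $H^2_\kappa$ bijectively onto $\ker\Pi(\tau)$, and $\|\psi\|_{H^1_\kappa}\lesssim\|\mathcal H(\tau)\psi\|_\kappa$.*
2. $\|\Pi(\tau)-\Pi(\tau')\|\lesssim|\tau-\tau'|$.
3. *$|g_\tau|\lesssim1$, and $g_\tau=(B_\tau\cos(\xi x+\vartheta_\tau),0)+O(e^{-x})$ for $x\ge0$. Moreover $|B_\tau|\asymp1$ and $\vartheta_\tau\to0$ as $\tau\to\infty$.*

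*Proof.* First take $W=0$ and solve $\mathcal H(\tau)\psi=F$. The second component is a convolution with $e^{-\mu|x|}/2\mu$, where $\mu=\sqrt{1+\tau}$. The first is given for $x\ge0$ by the Volterra formula
$$\psi_+(x)=-\int_x^\infty\frac{\sin\xi(y-x)}\xi F_+(y)\,dy.\tag{4}$$
It matches its reflection at $0$ exactly when $\int F_+\cos\xi x=0$. So the free operator has Fredholm index $-1$. Young's inequality gives $\|\psi'\|_\kappa+\xi\|\psi\|_\kappa\lesssim\|F\|_\kappa$.

The perturbation $W$ is compact, and $\mathcal H(\tau)$ is injective by Proposition 2. Hence its range is closed with a one-dimensional annihilator, which is the stated line. The bound in part 1 follows by absorbing $W$ when $\tau$ is large, and by continuity on compact sets of $\tau$.

If $F=\mathcal H(\tau)\psi$, then $\Pi(\tau')F=(\tau'-\tau)\Pi(\tau')\sigma_3\psi$. So $\|\Pi(\tau')(1-\Pi(\tau))\|\lesssim|\tau-\tau'|$. Exchanging $\tau,\tau'$ and taking adjoints gives part 2.

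For part 3, use $\|Wg\|_{L^1}\lesssim1$ in the formulas
$$g_-=\frac{e^{-\mu|\cdot|}}{2\mu}*(Wg)_-,\qquad g_+=g_+(0)\cos\xi x-\int_0^x\frac{\sin\xi(x-y)}\xi(Wg)_+\,dy.$$
They give $g=(g_+(0)\cos\xi x,0)+O(1/\xi)$. Since $\|\cos\xi x\|_{-\kappa}\asymp1$, the function $g$ is uniformly bounded, and $|g_+(0)|\asymp1$ for large $\tau$. Now insert $|Wg|\lesssim e^{-|x|}$ in the same formulas. ∎

We work with functions $w(\theta,x)=\sum_{k\in\mathbb Z}w_k(x)e^{-ik\theta}$ with real even coefficients. We say $w$ has *degree* at most $n$ if $w_k=0$ for $|k|>n$. We call $w$ *normalized* if $\int(w_1\Xi_+-w_{-1}\Xi_-)=0$. Put
$$\mathcal X^l=H^l_\theta H^1_\kappa,\quad\mathcal Y^l=H^l_\theta L^2_\kappa,\quad\mathcal T_\Omega=i\Omega\partial_\theta-L,\quad E=\Xi_+e^{-i\theta}+\Xi_-e^{i\theta}.$$
On the block $(w_k,w_{-k})$, $k\ge1$, the operator $\mathcal T_\Omega$ acts as $-\mathcal H(k\Omega)$. On $w_0$ it acts as $-L_+$. In particular $\mathcal T_\lambda E=0$. For $\Omega$ near $\lambda$, let $\Pi_\Omega$ act as $\Pi(k\Omega)$ on the blocks $k\ge N$ and as zero on the others.

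**Lemma 5.** *For $\Omega$ near $\lambda$ and $F\in\mathcal Y^l$, the equation*
$$\mathcal T_\Omega w+i\omega E_\theta+F=R\tag{5}$$
*has a unique solution with $w\in\mathcal X^l$ normalized, $\omega\in\mathbb R$ and $R\in\operatorname{Ran}\Pi_\Omega$. It satisfies $R=\Pi_\Omega F$ and $\|w\|_{\mathcal X^l}+|\omega|\lesssim\|F\|_{\mathcal Y^l}$. Replacing $\Omega$ by $\Omega'$ changes $(w,\omega,R)$ by $O(|\Omega-\Omega'|\,\|F\|_{\mathcal Y^{l+1}})$ in $\mathcal X^l\times\mathbb R\times\mathcal Y^l$.*

*If $\Omega=\lambda$ and $F$ has degree at most $n<N$, the weight $\kappa$ can be replaced by any $\beta\in(0,\sqrt{1-n\lambda})$.*

*Proof.* Lemma 4 handles the blocks $k\ge N$. For $k<N$ and $\Omega=\lambda$, the block has index zero from $H^2_\beta$ to $L^2_\beta$ when $\beta<\sqrt{1-k\lambda}$. It is injective on even functions unless $k=1$. For $k=1$, the kernel and cokernel are spanned by $\Xi$. The normalization removes the kernel, and $iE_\theta$, whose block is $\sigma_3\Xi$, complements the range. These finitely many isomorphisms persist for $\Omega$ near $\lambda$.

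The difference bound for $R$ is Lemma 4(2). For $(w,\omega)$, apply the first estimate to
$$\mathcal T_\Omega(w-w')+i(\omega-\omega')E_\theta=R-R'-i(\Omega-\Omega')w'_\theta.\qquad∎$$

Write $\mathcal N(h)=f(Q+h)-f(Q)-Df(Q)h$.

**Proposition 6.** *For small $\epsilon>0$ there are $\Omega=\Omega(\epsilon)$, $R^\epsilon\in\operatorname{Ran}\Pi_\Omega$ and $\Phi^\epsilon=Q+\epsilon(E+w^\epsilon)$, with $w^\epsilon$ normalized, such that*
$$i\Omega\Phi^\epsilon_\theta+\Phi^\epsilon_{xx}-\Phi^\epsilon+f(\Phi^\epsilon)=R^\epsilon=\Pi_\Omega\,\mathcal N(\Phi^\epsilon-Q).\tag{6}$$
*The triple $(w^\epsilon,\Omega-\lambda,R^\epsilon/\epsilon)$ is $O(\epsilon)$ in $\mathcal X^2\times\mathbb R\times\mathcal Y^2$, and is Lipschitz in $\epsilon$ with values in $\mathcal X^1\times\mathbb R\times\mathcal Y^1$.*

*Proof.* After division by $\epsilon$, (6) is (5) with $\Omega=\lambda+\omega$ and $F=\epsilon^{-1}\mathcal N(\epsilon(E+w))$. Since $\mathcal X^1\subset L^\infty$ and $Df$ is locally Lipschitz, on bounded sets
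$$\|\mathcal N(h)\|_{\mathcal Y^2}\lesssim\|h\|_{\mathcal X^2}^2,\qquad\|\mathcal N(h)-\mathcal N(h')\|_{\mathcal Y^1}\lesssim(\|h\|_{\mathcal X^1}+\|h'\|_{\mathcal X^1})\|h-h'\|_{\mathcal X^1}.$$
Given $(w,\omega)$ in a small closed ball of $\mathcal X^2\times\mathbb R$, solve (5) with this $\Omega$ and $F$. The output is $O(\epsilon)$. The ball is complete in the metric of $\mathcal X^1\times\mathbb R$. In that metric, Lemma 5 gives Lipschitz constant $O(\epsilon)$ in $(w,\omega)$ and $O(1)$ in $\epsilon$. The contraction principle applies. ∎

For $z=\epsilon e^{i\theta}$ write $\Phi[z]=\Phi^\epsilon(\theta)$, $R[z]=R^\epsilon(\theta)$ and $E[z]=\bar z\,\Xi_++z\,\Xi_-$. Set $\Phi[0]=Q$, $R[0]=0$ and $\Omega(0)=\lambda$. Sobolev embedding in $\theta$, equation (6) and Lemma 4(3) give:

* **(P1)** On $|z|\le\delta$, the maps $\Phi[z]-Q-E[z]\in H^1_\kappa$ and $R[z]\in L^2_\kappa$ have Lipschitz constant $O(\delta)$. Also $\Phi[z]$ is bounded in $H^2_\kappa$.
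* **(P2)** $R^\epsilon=\rho G^\epsilon$, where $\mathcal T_\Omega G^\epsilon=0$, only harmonics $|k|\ge N$ occur in $G^\epsilon$, and $\sup_x\|G^\epsilon(\cdot,x)\|_{L^2_\theta}\lesssim\|R^\epsilon\|_{\mathcal Y^0}$.

## 4. The mismatch does not vanish

**Theorem 7.** *$R^\epsilon\ne0$ for all sufficiently small $\epsilon>0$.*

The next lemma computes the radiation emitted by a simple zero. It uses that $p$ is not an odd integer. Define the real functions
$$d_n(t)=\frac1{2\pi}\int_{-\pi}^\pi f(1-e^{t-i\phi})e^{in\phi}\,d\phi.$$

**Lemma 8.** *There is a real $C_p\ne0$ such that, as $n\to\infty$ and $\xi/n\to0$,*
$$\int_{-T}^\infty d_n(t)e^{-\beta t+i\xi t}\,dt=(C_p+o(1))\,n^{-p-2},$$
*uniformly for $T\ge1$ and bounded real $\beta$.*

*Proof.* For $t<0$, the function $(1-e^{t-i\phi})^{(p+1)/2}(1-e^{t+i\phi})^{(p-1)/2}$ is holomorphic and bounded in $|\operatorname{Im}\phi|<|t|$. For $t>0$ use $f(1-e^w)=-f(e^w)f(1-e^{-w})$. Thus $|d_n(t)|\lesssim e^{-(n-1-p)|t|}$, and we may cut off smoothly to $|t|<1$.

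Away from $(t,\phi)=(0,0)$, integration by parts in $\phi$ gives $O(n^{-\infty})$. Since $f$ is multiplicative, what remains is the Fourier transform at $(\xi,n)$ of $m(t,\phi)f(t-i\phi)$, with $m\in C_c^\infty$ and $m(0)=-1/2\pi$.

By homogeneity and rotation covariance, the Fourier transform of $f(t-i\phi)$ equals
$$C(\xi-in)(\xi^2+n^2)^{-(p+3)/2}$$
away from the origin. Here $C\ne0$, since otherwise $f$ would be a polynomial. Convolution with the Schwartz function $\hat m$ multiplies this by $m(0)$, up to $O(n^{-p-3})$. Taking $\xi=0$ shows that $C_p$ is real. ∎

### Proof of Theorem 7

Suppose $R^\epsilon=0$ along a sequence $\epsilon\to0$. Write $\Phi=\Phi^\epsilon=Q+h$, so that $\mathcal T_\Omega h+\mathcal N(h)=0$. Put
$$Y=\lambda^{-1}\log(1/\epsilon),\qquad M=2N-2.$$
Fix $b\in(1/N,\lambda)$ so close to $\lambda$ that $1-nb<\sqrt{1-n\lambda}$ for $1\le n<N$. Constants below are independent of $\epsilon$.

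**Step 1: a first bound.** We claim
$$|h|\lesssim\sum_{n=1}^{N-1}\epsilon^ne^{-(1-nb)|x|}+\epsilon^Ne^{-\kappa|x|}.\tag{7}$$
Since $b<\lambda$, $N\lambda>1$ and $\kappa<1-(N-1)b$, this implies
$$|h|\lesssim\epsilon^cQ\quad(|x|\le Y),\qquad|\Phi|\lesssim e^{-Y-\kappa(|x|-Y)}\quad(|x|\ge Y).\tag{8}$$
For $N=2$, (7) follows from Proposition 6.

Let $N\ge3$. Then $p>4$ and $(M+1)\lambda<3$. We construct
$$h^a=\sum_{n=1}^M\epsilon^n\phi^{[n]},\qquad\Omega^a=\lambda+\sum_{n=1}^{M-1}\epsilon^n\lambda_n,\qquad\phi^{[1]}=E.$$
For $n\ge2$, use Lemma 5 to solve
$$\mathcal T_\lambda\phi^{[n]}+i\lambda_{n-1}E_\theta+\Big(\mathcal N^{[n]}+i\sum_{l=1}^{n-2}\lambda_l\phi^{[n-l]}_\theta\Big)=R^{[n]}.$$
Here $\mathcal N^{[n]}$ is the coefficient of $\epsilon^n$ in the Taylor expansion of $\mathcal N(h^a)$. It is $Q^p$ times a polynomial of weighted degree $n$ in the functions $\phi^{[l]}/Q$, $l<n$, and their conjugates.

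By induction, $\phi^{[n]}$ has degree at most $n$. Its coefficients lie in $H^1_{1-nb}$ for $n<N$ and in $H^1_\kappa$ for $n\ge N$. Indeed, these properties at lower orders give $|\phi^{[l]}|\lesssim e^{lb|x|}Q$, hence $|\mathcal N^{[n]}|\lesssim e^{-(p-nb)|x|}\le e^{-|x|}$, and Lemma 5 applies. In particular $h^a$ and $Q+h^a$ satisfy (7) and (8).

Consider the remainder $\mathcal N(h^a)-\sum_{n\le M}\epsilon^n\mathcal N^{[n]}$. For $|x|\le Y$ it is $O(\epsilon^{M+1}e^{-(p-3)|x|})$ by Taylor's theorem. For $|x|\ge Y$ each term is $O(e^{-pY-2\kappa(|x|-Y)})$. As $e^{-(p-\kappa)Y}\le\epsilon^{M+1}$,
$$\mathcal T_{\Omega^a}h^a+\mathcal N(h^a)=R^a+O_{\mathcal Y^0}(\epsilon^{M+1}),\qquad R^a=\sum\epsilon^nR^{[n]}.$$

Put $w=h-h^a$, which is normalized, and $\omega=\epsilon(\Omega-\Omega^a)$. Subtraction gives
$$\mathcal T_\Omega w+i\omega E_\theta+R^a+F=0,\qquad\|F\|_{\mathcal Y^0}\lesssim\epsilon(\|w\|_{\mathcal X^0}+|\omega|)+\epsilon^{M+1}.$$
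Thus $\Pi_\Omega R^a=-\Pi_\Omega F$. Since $R^a=\Pi_\lambda R^a$ has bounded degree, Lemma 4(2) gives $\|R^a\|_{\mathcal Y^0}\lesssim\|F\|_{\mathcal Y^0}$. Lemma 5 now yields
$$\|h-h^a\|_{\mathcal X^0}\lesssim\epsilon^{M+1},\qquad|\Omega-\Omega^a|\lesssim\epsilon^M.\tag{9}$$
Interpolating with $\|w\|_{\mathcal X^1}\lesssim\epsilon^2$ gives $\sup_\theta\|w\|_{H^1_\kappa}\lesssim\epsilon^N$. This proves (7).

**Step 2: tail amplitudes.** Let $f_k=f(\Phi)_k$, so that $-\Phi_k''+(1-k\Omega)\Phi_k=f_k$. For $k\ge N$ put $\xi_k=\sqrt{k\Omega-1}$. For all $k<N$ put
$$\mu_k=\sqrt{1-k\Omega},\qquad a_k=\frac1{2\mu_k}\int_{-\infty}^Ye^{\mu_ky}f_k(y)\,dy.$$
By (8), $a_0=a_*+O(\epsilon^c)$, where $a_*=\frac12\int e^yQ^p=\lim_{x\to\infty}e^xQ>0$. By (8) and dominated convergence, with $\mu=\sqrt{1-\lambda}$,
$$\frac{a_1}\epsilon\to\frac1{2\mu}\int e^{\mu y}(W\Xi)_+\,dy=\lim_{x\to\infty}e^{\mu x}\Xi_+\ne0.$$

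When $N\ge3$, put $f^{[n]}=Df(Q)\phi^{[n]}+\mathcal N^{[n]}=O(e^{-(p-nb)|x|})$. For $1\le k<N$ we have
$$a_k=\frac1{2\mu}\sum_{n=k}^M\epsilon^n\int_{\mathbb R}e^{\mu y}f^{[n]}_k\,dy+O(\epsilon^M),\qquad\text{now with }\mu=\sqrt{1-k\Omega^a}.$$
On $|y|\le Y$ this follows from (9) and the Taylor remainder above, which is integrable against $e^{|y|}$ since $p>4$. The region $|y|>Y$ contributes $O(e^{-(p-1)Y})=O(\epsilon^{M+1})$. The main term is a fixed analytic function of $\epsilon$.

So for every $N\ge2$ there are integers $n_k\in[k,M]$, with $n_1=1$, such that
$$|a_k|\lesssim\epsilon^{n_k},\qquad\text{and}\quad|a_k|\asymp\epsilon^{n_k}\ \text{ if }n_k<M\qquad(1\le k<N).$$
Because $\lambda$ is not exceptional, $n_k/\nu_k$ attains its minimum at a single index $J$. From $k\lambda/2<\nu_k<k\lambda$ we get
$$1/\lambda<n_J/\nu_J\le1/\nu_1<2/\lambda<M/\nu_J.$$
In particular $n_J<M$.

Define $X$ by $|a_J|e^{-\mu_JX}=a_0e^{-X}$. As $\Omega-\lambda=O(\epsilon)$, we have $X=(n_J/\nu_J)\log(1/\epsilon)+O(1)$. Consequently
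$$(1+c)Y\le X\le(2-c)Y,\qquad|a_k|e^{(1-\mu_k)X}\lesssim\epsilon^c\quad(1\le k<N,\ k\ne J).\tag{10}$$

**Step 3: two terms dominate the tail.** Fix $p'\in(1,2)$ so close to $2$ that $e^{-p'Y}\lesssim\epsilon^ce^{-X}$. The norms $\|f(\Phi)(\cdot,x)\|_{H^1_\theta}$ are bounded, so Cauchy–Schwarz and interpolation give
$$\sum_k\langle k\rangle^{-1/2}|f_k(x)|\lesssim\|f(\Phi)(\cdot,x)\|_{H^{1-p'/p}_\theta}\lesssim\sup_\theta|\Phi(\theta,x)|^{p'}.\tag{11}$$

Let $x\ge Y$. For $k\ge N$, the coefficient $\Phi_k$ is given by (4) with source $f_k$. For $k<N$,
$$\Phi_k=a_ke^{-\mu_kx}+\frac1{2\mu_k}\int_Y^\infty e^{-\mu_k|x-y|}f_k\,dy.$$
We have $\mu_k,\xi_k\gtrsim\langle k\rangle^{1/2}$ and $\mu_k\ge\kappa+c$. By (8) and (11), the integral terms sum to $O(e^{-p'Y-\kappa(x-Y)})$. Since $\mu_{-1}$ and $p'$ exceed $1$,
$$\sum_{k<0}|a_k|e^{-\mu_kx}\lesssim\int_{-\infty}^Ye^{-\mu_{-1}(x-y)}\min(1,e^{-p'y})\,dy\lesssim\epsilon^ce^{-x}.$$
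Hence, for $x\ge Y$,
$$\Phi=\sum_{k=0}^{N-1}a_ke^{-\mu_kx-ik\theta}+O\big(\epsilon^ce^{-x}+\epsilon^ce^{-X-\kappa(x-Y)}\big).\tag{12}$$

Put $\nu=1-\mu_J$ and
$$P=a_0e^{-x}+a_Je^{-\mu_Jx-iJ\theta}=a_0e^{-x}\big(1\pm e^{\nu(x-X)-iJ\theta}\big).$$
This function has simple zeros on the circle $x=X$.

By (10) and (12) there is $c_0\in(0,\frac12]$ such that, uniformly for $X_1\in[Y,X]$ and $x\ge X_1$,
$$|\Phi|+|P|+Q\lesssim e^{-X_1-\kappa(x-X_1)},\qquad|\Phi-P|\lesssim\epsilon^{c_0}e^{-X_1-\kappa(x-X_1)}.\tag{13}$$
Take $X_1=X-\sigma\log(1/\epsilon)$, with $0<\sigma\le c_0/(2p)$ fixed and so small that $X_1>Y$. Then (8), (10), (12) and $a_0=a_*+O(\epsilon^c)$ give $c_1>0$ with
$$|h|\lesssim\epsilon^{c_1}Q\qquad(|x|\le X_1).\tag{14}$$

**Step 4: the region $|x|\le X_1$ contributes little to high harmonics.** Write $h_{\le K}$ and $h_{>K}$ for the parts of $h$ with $|k|\le K$ and $|k|>K$. Fix an integer $n_*\ge2$ with $\epsilon^{c_1n_*}\le\epsilon e^{-pX}$.

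For fixed $K\ge N$ we have $\mathcal N(h)=\mathcal N(h_{\le K})+O_K(\epsilon|h_{>K}|)$. On $|x|\le X_1$, Taylor's theorem and (14) show that $\mathcal N(h_{\le K})$ has degree at most $n_*K$, up to an error $O_K(\epsilon^{c_1n_*}Q^p)$. Thus
$$\|1_{|x|\le X_1}\mathcal N(h)_{>n_*K}\|_{\mathcal Y^0}\lesssim_K\epsilon\big(\|h_{>K}\|_{\mathcal Y^0}+e^{-pX}\big).\tag{15}$$

By (13), $\|1_{|x|>X_1}\mathcal N(h)\|_{\mathcal Y^0}\lesssim e^{-(p-\kappa)X_1}$. Lemma 5, applied to the harmonics above $n_*K$, gives
$$\|h_{>n_*K}\|_{\mathcal Y^0}\lesssim_K\epsilon\|h_{>K}\|_{\mathcal Y^0}+e^{-(p-\kappa)X_1}.$$
After $\lceil2p/\lambda\rceil$ iterations we obtain a fixed $K$ with $\|h_{>K}\|_{\mathcal Y^0}\lesssim e^{-(p-\kappa)X_1}$. Insert this in (15) and use $e^{\kappa X_1}\le e^{2\kappa Y}\le\epsilon^{-1/2}$. For some $K_*$ independent of $\epsilon$,
$$\|1_{|x|\le X_1}\mathcal N(h)_{>K_*}\|_{\mathcal Y^0}\lesssim\epsilon^{1/2}e^{-pX_1}.\tag{16}$$

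**Step 5: contradiction.** By (6), $R^\epsilon=0$ means
$$\int_0^\infty\big(\mathcal N(h)_k,\mathcal N(h)_{-k}\big)\cdot g_{k\Omega}\,dx=0\qquad(k\ge N).$$
On $[0,X_1]$ we use (16). On $[X_1,\infty)$, (13) gives
$$\mathcal N(h)=f(P)-\big[f(Q)+Df(Q)(P-Q)\big]+O\big(\epsilon^{c_0}e^{-pX_1-\kappa(x-X_1)}\big),$$
and the bracket has degree at most $J$. Increasing $K_*$ if needed, Lemma 4(3) gives, uniformly for $k>K_*$,
$$\Big|\int_{X_1}^\infty f(P)_k\cos(\xi_kx+\vartheta_{k\Omega})\,dx\Big|\lesssim\epsilon^{c_0}e^{-pX_1}\le\epsilon^{c_0/2}e^{-pX}.\tag{17}$$

Take $k=Jn$ with $X^4\le n\le2X^4$. Then $f(P)_k=\pm a_0^pe^{-px}d_n(\nu(x-X))$, and $\xi_k/n\to0$. By Lemma 8, the left side of (17) equals
$$a_0^p\,\nu^{-1}e^{-pX}n^{-p-2}\,\big|C_p\cos(\xi_{Jn}X)+o(1)\big|.$$
Over this range of $n$, the phase $\xi_{Jn}X$ has increments $O(1/X)$ and total variation tending to infinity. So some $n$ has $\cos(\xi_{Jn}X)\ge\frac12$. Then (17) gives $X^{-4(p+2)}\lesssim\epsilon^{c_0/2}$, which contradicts $X\lesssim\log(1/\epsilon)$. ∎

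## 5. Proof of Theorem 1

We choose a large $A$, and then $\delta$ in (2) small in terms of $A$. Constants are independent of $A$ and $\delta$ unless indicated.

### 5.1 Modulation

Write
$$u(t,x)=e^{i\gamma+iv(x-y)}\ell^{-\alpha}\,(\Phi[z]+\eta)\Big(\frac{x-y}\ell\Big),\qquad\frac{ds}{dt}=\ell^{-2}.$$
We impose $\langle i\eta,\phi\rangle=0$ for the five functions in (3) other than $Q'$, together with $\langle i\eta,\Phi[z]_x\rangle=0$.

Near $Q$, these six pairings are functions of the six real parameters $(\gamma,y,\ell,v,z)$. By (P1) and nondegeneracy on $\mathcal Z$, they differ from an invertible affine map by a map with small Lipschitz constant. They are also Lipschitz in $u\in H^{-1}$, and $u_t$ is bounded in $H^{-1}$. The contraction principle and (2) therefore give locally Lipschitz parameters for all times, with
$$|\ell-1|+|v|+|z|+\|\eta\|_{H^1}\lesssim\delta.$$

Define $m=(m_1,\dots,m_5)\in\mathbb R^4\times\mathbb C$ by
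$$m=\big(\gamma_s-vy_s+v^2\ell^2-1,\ \ y_s/\ell-2v\ell,\ \ \ell_s/\ell,\ \ \ell v_s,\ \ z_s-i\Omega(|z|)z\big),$$
and put $\mathcal M=m_1+im_2\partial_x+im_3\Lambda+m_4x$. Write $\Phi=\Phi[z]$ and $R=R[z]$. By (P1), for almost every $s$,
$$\partial_s\Phi=\Omega\Phi_\theta+\Delta,\qquad\Delta\text{ even},\qquad\|\Delta-E[m_5]\|_{H^1_\kappa}\lesssim\delta|m|.$$
Equations (1) and (6) give
$$i\eta_s+\eta_{xx}-\eta+f(\Phi+\eta)-f(\Phi)=-R-i\Delta+\mathcal M(\Phi+\eta).\tag{18}$$

Set
$$r=\|R\|_\kappa,\qquad d=\|\eta\|_{-\kappa/4},\qquad\mathcal D=\|(\zeta\eta)_x\|_{L^2}+d.$$
Then
$$|\zeta\eta|\lesssim\langle x\rangle^{1/2}\mathcal D,\qquad\|\eta\|_{H^1_{-\kappa/4}}+\|\eta_x\|_{L^2(|x|\le2A)}+A^{-1}\|\eta\|_{L^2(|x|\le2A)}\lesssim\mathcal D.\tag{19}$$
The map $Z(m)=\mathcal MQ-iE[m_5]$ is a linear isomorphism onto $i\mathcal Z$. We can rewrite (18) as
$$i\eta_s-L\eta=-R+Z(m)+F,\qquad\|F\|_{-\kappa/4}\lesssim\delta(d+|m|).\tag{20}$$

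Differentiate $\langle i\eta,\Phi_x\rangle=0$, using (6), (18) and the evenness of $\Phi,R,\Delta$. The linear terms cancel, leaving
$$\tfrac12m_4\|\Phi\|_{L^2}^2=-\langle f(\Phi+\eta)-f(\Phi)-Df(\Phi)\eta,\Phi_x\rangle+\langle\eta_x,R+i\Delta\rangle+\langle\mathcal M\eta,\Phi_x\rangle.$$
Thus $|m_4|\lesssim\mathcal D(\mathcal D+r+|m|)$.

For every fixed $\phi\in\mathcal Z$ we have $\langle i\eta,\phi\rangle=O(\delta d)$. Since $L\mathcal Z\subset i\mathcal Z$, also $\langle L\eta,\phi\rangle=O(\delta d)$. Pair (20) with the five fixed test functions, and note that $\langle Z(m),Q'\rangle=-\frac12m_4\|Q\|_{L^2}^2$. As $\mathcal D\lesssim\delta$, we obtain
$$|m|\lesssim r+\delta\mathcal D,\qquad|m_4|\lesssim\mathcal D(\mathcal D+r).\tag{21}$$

### 5.2 The mismatch controls the radiation

Write (18) as $i\eta_s+\eta_{xx}-\eta+f(\eta)=\mathcal M\eta+\mathcal S$. Since $|f(\Phi+\eta)-f(\Phi)-f(\eta)|\lesssim|\Phi||\eta|$,
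$$\|\mathcal S\|_{\kappa/2}\lesssim d+r+|m|.\tag{22}$$
Let $\varphi=\int_0^x\zeta^2$, $w=\zeta\eta$ and $I=\int\varphi\operatorname{Im}(\bar\eta\eta_x)$. The local momentum identity, justified for $H^1$ solutions by the usual regularization, reads
$$\begin{aligned}\ell^{2\alpha}(\ell^{-2\alpha}I)_s={}&2\|w_x\|_{L^2}^2-\frac1A\int\frac{|w|^2}{\langle x\rangle^3}-\frac{p-1}{p+1}\int\zeta^2|\eta|^{p+1}+\langle\mathcal S,2\varphi\eta_x+\varphi'\eta\rangle\\&-\int(m_2+m_3x)\operatorname{Im}(\bar ww_x)-m_4\int\varphi|\eta|^2.\end{aligned}$$
By (19), the second term is $O(\mathcal D^2/A)$. Since $|\varphi|\le\min(|x|,A)$, the fourth is $O(\mathcal D(d+r+|m|))$. The last two are $O(A\delta|m|\mathcal D+A\delta^2|m_4|)$.

For the third term we follow [KMM]. It is comparable to $\mathcal K=\int e^{(p-1)|x|/A}|w|^{p+1}$. Integrate by parts on each half-line; the boundary terms at $0$ have the favorable sign. This gives
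$$\mathcal K\lesssim A\int e^{(p-1)|x|/A}|w|^p|w_x|\lesssim A\|\eta\|_\infty^{(p-1)/2}\mathcal K^{1/2}\|w_x\|_{L^2},$$
so $\mathcal K\lesssim A^2\delta\mathcal D^2$.

With (21), it follows that $\ell^{2\alpha}(\ell^{-2\alpha}I)_s\ge\frac12\mathcal D^2-C(d^2+r^2)$. Also $|I|\lesssim A\delta^2\le1$. Writing $\|\cdot\|_T$ for the norm of $L^2(0,T)$, we get
$$\|\mathcal D\|_T\lesssim1+\|d\|_T+\|r\|_T.$$

Next multiply (20) and its conjugate by a time cutoff supported in $[0,T]$ and equal to $1$ on $[1,T-1]$. Take the Fourier transform in time, apply Lemma 3 with $\beta=\kappa/4$, and use Plancherel's theorem and (21). This gives
$$\|d\|_T\le C\sigma\|\mathcal D\|_T+C'_\sigma\big(1+\|r\|_T+\delta\|\mathcal D\|_T\big).$$
Fix $\sigma$ small, independently of $A$. The last two inequalities yield
$$\|\mathcal D\|_T\le C_*(1+\|r\|_T),\tag{23}$$
with $C_*$ independent of $A$ and $T$.

### 5.3 The radiation controls the mismatch

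Let $\mathcal I=[s_0,s_0+A^2]$, and write $\|\cdot\|_{\mathcal I}$ for the norm of $L^2(\mathcal I)$. With $z(s_0)=\epsilon e^{i\theta_0}$ and $\theta(s)=\theta_0+\Omega(\epsilon)(s-s_0)$, put
$$\tilde z=\epsilon e^{i\theta(s)},\qquad G(s)=G^\epsilon(\theta(s)),\qquad\varrho=\big\|\,\|R[\tilde z]\|_\kappa\big\|_{\mathcal I}.$$
By periodicity and (P2),
$$R[\tilde z]=\rho G,\qquad iG_s=LG,\qquad\varrho\asymp A\|R^\epsilon\|_{\mathcal Y^0},\qquad\sup_x\|G(\cdot,x)\|_{\mathcal I}\lesssim\varrho.$$
Gronwall's inequality and (P1) give
$$\sup_{\mathcal I}|z-\tilde z|\le C_A\|m\|_{\mathcal I},\qquad\big\|\,\|R-\rho G\|_\kappa\big\|_{\mathcal I}\le C_A\delta\|m\|_{\mathcal I}.\tag{24}$$

The functional $\phi\mapsto\langle iG(s),\phi\rangle$ on $\mathcal Z$ solves a constant-coefficient linear system with frequencies $0,\pm\lambda$. But $G$ contains only the frequencies $k\Omega$ with $|k|\ge N$. So the functional vanishes, and $\langle Z(m),G\rangle=0$.

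Let $\chi(x)$ be a standard cutoff equal to $1$ on $[-A,A]$ and supported in $[-2A,2A]$. By (20),
$$\frac d{ds}\langle i\eta,\chi G\rangle=-\langle R,\chi G\rangle+\langle2\chi'\eta_x+\chi''\eta,G\rangle-\langle Z(m),(1-\chi)G\rangle+\langle F,\chi G\rangle.$$
Multiply by $\sin^2(\pi(s-s_0)/A^2)$ and integrate over $\mathcal I$. We use (19) and $\|G\|_{L^2(\mathcal I\times[-2A,2A])}\lesssim A^{1/2}\varrho$.

* The left side, after integration by parts in $s$, is $O(A^{-2}\cdot A\|\mathcal D\|_{\mathcal I}\cdot A^{1/2}\varrho)$.
* By (24), the integral of $\langle R,\chi G\rangle$ is at least $c\varrho^2-C_A\delta\|m\|_{\mathcal I}\varrho$ for large $A$.
* The commutator term is $O(A^{-1}\|\mathcal D\|_{\mathcal I}\cdot A^{1/2}\varrho)$.
* The term with $Z(m)$ is $O(e^{-\kappa A}\|m\|_{\mathcal I}\varrho)$.
* The term with $F$ is at most $C_A\delta(\|d\|_{\mathcal I}+\|m\|_{\mathcal I})\varrho$.

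Together with (24), these give
$$\varrho+\|r\|_{\mathcal I}\lesssim(A^{-1/2}+C_A\delta)(\|\mathcal D\|_{\mathcal I}+\|m\|_{\mathcal I}).$$
Using (21) to absorb $m$, we conclude that
$$\varrho+\|r\|_{\mathcal I}\le CA^{-1/2}\|\mathcal D\|_{\mathcal I}.\tag{25}$$

### 5.4 Conclusion

Square (25) and sum over consecutive intervals of length $A^2$. For $A$ large, (23) then gives
$$\mathcal D,\ r,\ m\in L^2(0,\infty).$$
By (25), $\|R^{\epsilon_n}\|_{\mathcal Y^0}\to0$, where $\epsilon_n=|z(nA^2)|$. The function $\epsilon\mapsto\|R^\epsilon\|_{\mathcal Y^0}$ is continuous, and by Theorem 7 it is positive on $(0,C\delta]$. Hence $\epsilon_n\to0$, and (24) gives $z(s)\to0$.

For each test function $\phi$, the function $\langle\eta(s),\phi\rangle$ is square integrable, and it is Lipschitz by (20). So it tends to zero. Since $\eta$ is bounded in $H^1$, it converges to zero weakly in $H^1$ and locally uniformly.

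By (21), $v_s\in L^1$, so $v$ has a limit $v_+$. Finally,
$$\frac d{ds}\big(\ell^{1-2\alpha}\|\eta\|_{L^2}^2\big)=2\ell^{1-2\alpha}\langle\mathcal S,i\eta\rangle,$$
which is integrable by (22). The mass $\ell^{1-2\alpha}\|\Phi+\eta\|_{L^2}^2$ is conserved, so
$$\ell^{1-2\alpha}\big(\|\Phi\|_{L^2}^2+2\langle\Phi,\eta\rangle\big)$$
converges. The bracket tends to $\|Q\|_{L^2}^2$, and $2\alpha\ne1$. Thus $\ell$ has a limit $\ell_+$, and Theorem 1 follows. ∎
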